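\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\capa}{cap}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{Sharp limits of integral geometric tests for analytic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

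\begin{document}

\begin{abstract}
  Any measured family of planar sets defines a functional on compact sets, namely
  the measure of those members which hit the set. Straight lines give the Favard
  length. We prove that no such functional has the same null sets as analytic
  capacity, so Vitushkin's conjecture cannot be repaired by a change of the family.
  More precisely, removability of sets of $\sigma$-finite $\HM^h$ measure can be
  tested in this way if and only if $\liminf_{r \to 0} h(r)/r > 0$. We also show
  that on unions of dyadic squares of side $2^{-N}$ every such functional distorts
  analytic capacity by a factor of at least $cN/\log^5 N$. Brownian motion attains
  the factor $CN$.
\end{abstract}

\maketitle

\section{Introduction}

Many classes of exceptional sets in analysis can be recognized by a hitting test.
One fixes a random or measured family of sets, and a given set is exceptional exactly
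when almost every member of the family misses it. The model case is Kakutani's
theorem, which describes sets of zero logarithmic or Newtonian capacity by means of
Brownian paths; see the book of M\"orters and Peres~\cite{MP}. In this paper we decide
whether such a test exists for the removable singularities of bounded analytic
functions.

The \emph{analytic capacity} of a compact set $E \subseteq \CC$ is
\[
  \gamma(E) = \sup \big\{ |f'(\infty)| :
  f \text{ is analytic on } \CC \setminus E, \ |f| \le 1 \big\} \,,
\]
and $E$ is removable if and only if $\gamma(E) = 0$. Given a family
$(F_\omega)_{\omega \in \Omega}$ of planar sets and a $\sigma$-finite measure $\lambda$
on $\Omega$ (see Definition~\ref{def:family}), we define the \emph{hitting functional}
\[
  T(E) = \lambda \big( \{ \omega : F_\omega \cap E \ne \emptyset \} \big) \,.
\]
The family \emph{detects removability} in a class of compact sets if, in this class,
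$T(E) = 0$ is equivalent to $\gamma(E) = 0$. Its \emph{distortion} $D_N$ is the infimum
of $b/a$ over all $a,b \in (0,\infty)$ such that
\begin{equation}
  \label{eq:ab}
  a \gamma(E) \le T(E) \le b \gamma(E)
\end{equation}
for every union $E \subseteq [0,1]^2$ of closed dyadic squares of side $2^{-N}$.

For straight lines $T$ is the Favard length $\Fav$, and Vitushkin~\cite{Vit}
conjectured that lines detect removability. This is true for sets of $\sigma$-finite
length, by the projection theorem of Besicovitch and the work of
Calder\'on~\cite{Cal}, David~\cite{Dav} and Tolsa~\cite{Tol03}. Mattila~\cite{Mat86}
disproved the general conjecture by showing that the condition $\Fav(E) = 0$ is not
conformally invariant. His objection leaves open the possibility that lines are merely
the wrong family, and that circles, conformal images of lines or paths of some random
process would do. We prove that no family works, and we find where the failure begins.

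\begin{thm*}\
  \begin{itemize}
  \item Let $h$ be a gauge function. A family which detects removability among compact
    sets of $\sigma$-finite $\HM^h$ measure exists if and only if
    $\liminf_{r \to 0} h(r)/r > 0$. In particular, no family detects removability
    among all compact sets.
  \item Every family satisfies $D_N \ge cN/\log^5 N$ for all $N \ge 2$, where $c > 0$
    is an absolute constant.
  \end{itemize}
  Moreover, the second statement is optimal up to the power of the logarithm, since
  Brownian paths in $\R^3$ give $D_N \le CN$.
\end{thm*}

No regularity or invariance of the family is assumed. Both statements come from one
random set, a Venetian blind which turns slowly and with a random speed. In
\S\ref{sec:blind} we show that its Menger curvature is small, and in \S\ref{sec:hit}
that it is unlikely to hit any prescribed thin set. The second statement is proved in
\S\ref{sec:dist} and the first one in \S\ref{sec:constr}.

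The closest earlier results concern lines. Non-removable sets of zero Favard length
were constructed by Jones and Murai~\cite{JM} and, using curvature of measures, by
Joyce and M\"orters~\cite{JoMo}. Recently Chang, D\k{a}browski and Del Nin~\cite{CDD}
obtained such sets as random Cantor sets; see also Peres and Solomyak~\cite{PS}. Upper
bounds for the Favard lengths attached to certain nonlinear projections were proved by
{\L}aba, McDonald and Taylor~\cite{LMT}. All these arguments use the geometry of a
specific family. We know of no earlier result for analytic capacity which covers
arbitrary families.

The question also arises in Choquet's theory. Sarkar~\cite{Sar} has just proved that
$\gamma$ is strongly subadditive, that is, alternating of order two. By Choquet's
theorem~\cite{Cho}, a capacity which is alternating of infinite order is the hitting
functional of a family of closed sets. Hence no capacity of the latter kind has even
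the same null sets as $\gamma$.

Several ingredients of our proof are known. Venetian blinds are classical
(see~\cite{Fal}), and a slow rotation is the mechanism of the example in~\cite{JoMo}.
Menger curvature is estimated through angles between secants, as is done for
$C^{1,\alpha}$ curves by Kolasi\'nski and Szuma\'nska~\cite{KS}. We look at a random
tree from a size-biased leaf, as in Lyons, Pemantle and Peres~\cite{LPP}, and we use
the second moment method for percolation on trees, as in Lyons~\cite{Lyo} and
Peres~\cite{Per}. The main new point is Theorem~\ref{thm:hit}, which applies to an
arbitrary target set.

One half of Vitushkin's conjecture, the implication $\Fav(E) > 0 \Rightarrow
\gamma(E) > 0$, is still open and we do not address it. For its present state
see~\cite{CT}, \cite{Dab} and the survey~\cite{Tol26}.

\begin{rem}
  The symbols $c$ and $C$ stand for positive absolute constants, not necessarily the
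  same at each occurrence. A subscript $\varepsilon$ indicates dependence on
  $\varepsilon$.
\end{rem}

\section{Preliminaries}

We write $B(x,r)$ for the closed disc, $|A|$ for the area of a set $A \subseteq \CC$ and
$\|\nu\|$ for the total mass of a measure. Note that the difference set $A - A'$ consists
of those $z$ for which $z + A'$ meets $A$. Dyadic squares are half-open unless we call
them closed. A dyadic square $Q$ of side $\ell(Q) = 2^{-k}$ has \emph{level} $k$. For a
finite collection $\cC$ of dyadic squares we set
\[
  \Lambda(\cC) = \sum_{Q \in \cC} \ell(Q) \,.
\]
A \emph{gauge} is a nondecreasing function $h \ge 0$ on $[0,\infty)$ with $h(0+) = 0$,
and $\HM^h$ is the corresponding Hausdorff measure.

\begin{defin}
  \label{def:family}
  A \emph{family} consists of a standard Borel space $\Omega$, a $\sigma$-finite Borel
  measure $\lambda$ on $\Omega$ and sets $F_\omega \subseteq \CC$ such that
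  $\{(\omega,x) : x \in F_\omega\}$ is a Borel subset of $\Omega \times \CC$.
\end{defin}

For a Borel set $E$ the set $\{\omega : F_\omega \cap E \ne \emptyset\}$ is analytic, so
$T(E)$ is well defined. We shall also use the Jankov--von Neumann
theorem~\cite[Theorem 18.1]{Kec}: from the nonempty sections of a Borel subset of a
product of standard Borel spaces one can select points in a universally measurable way.

\begin{defin}
  The \emph{Menger curvature} $c(x,y,z)$ is the inverse of the circumradius of the
  triangle $xyz$, and it is $0$ for degenerate triangles. The \emph{curvature} of a
  measure $\mu$ is
  \[
    c^2(\mu) = \iiint c(x,y,z)^2 \, d\mu(x) \, d\mu(y) \, d\mu(z) \,.
  \]
\end{defin}

If $\phi$ is the angle between the secants $xy$ and $yz$, then the law of sines gives
\begin{equation}
  \label{eq:sine}
  c(x,y,z) = \frac{2 \sin \phi}{|x-z|} \le \frac{2}{|x-z|} \,.
\end{equation}

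We need three facts about analytic capacity of compact sets (see~\cite{Tol14}). The
first is Painlev\'e's estimate $\gamma(E) \le C \HM^1_\infty(E)$, where $\HM^1_\infty$ is
the Hausdorff content. The other two are stated below.

\begin{thm}[Melnikov \cite{Mel}]
  \label{thm:mel}
  If $E$ supports a probability measure $\mu$ such that $\mu(B(x,r)) \le Ar$ for all
  $x$ and $r$, and $c^2(\mu) \le A^2$, then $\gamma(E) \ge c/A$.
\end{thm}

\begin{thm}[\cite{Cal}, \cite{Dav}, \cite{Tol03}]
  \label{thm:dt}
  If $E$ has $\sigma$-finite $\HM^1$ measure, then $\gamma(E) = 0$ if and only if
  $\Fav(E) = 0$.
\end{thm}

\section{Slowly turning blinds have small Menger curvature}
\label{sec:blind}

Here we define our random set and bound its analytic capacity from below. Fix integers
$S \ge 1$ and $m \ge 10^6$ and set
\[
  \beta = \frac{2\pi}{m} \,, \qquad n = Sm \,.
\]
A \emph{word} is a sequence $u = (u_0,\ldots,u_{k-1}) \in \{-1,1\}^k$. We write $|u| = k$
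and denote by $u|j$ its prefix of length $j$. Two words \emph{split at $k$} if $k$ is the
first index at which they differ.

\begin{defin}
  Take the following independent, uniformly distributed random variables:
  $\theta_0 \in [0,2\pi]$, the speeds $v_0,\ldots,v_{S-1} \in [\beta,2\beta]$, and
  $g_u \in B(0,\beta/20)$ for all words with $1 \le |u| \le n$. Set
  $\theta_{k+1} = \theta_k + v_{\lfloor k/m \rfloor}$ and
  \[
    X_u = \sum_{k < |u|} 2^{-k-1} \big( u_k e^{i\theta_k} + g_{u|(k+1)} \big) \,,
    \qquad
    t_u = \sum_{k < |u|} 2^{-k-1} u_k \,.
  \]
  The \emph{blind with $S$ turns} is the set
  $\Gamma = \bigcup_{|u| = n} B(X_u,2^{-n})$. By $\mu_\Gamma$ we denote the probability
  measure which spreads the mass $2^{-n}$ uniformly over each disc
  $B_u = B(X_u,2^{-n}/100)$, $|u| = n$.
\end{defin}

The numbers $t_u$ with $|u| = n$ form an arithmetic progression of step $2^{1-n}$.
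If $u$ is a prefix of $u'$, then
\begin{equation}
  \label{eq:tail}
  |X_{u'} - X_u| + 2^{-|u'|} \le 1.1 \cdot 2^{-|u|} \,.
\end{equation}
In particular $\Gamma \subseteq B(0,2)$.

\begin{thm}
  \label{thm:blind}
  Every realization of the blind satisfies $\mu_\Gamma(B(x,r)) \le Cr$ for all $x$ and
  $r$, and $c^2(\mu_\Gamma) \le CS$. Consequently $\gamma(\Gamma) \ge c S^{-1/2}$.
\end{thm}

We first describe the secants of $\Gamma$.

\begin{lem}
  \label{lem:secant}
  If words $u$ and $u'$ of length $n$ split at $k$, then
  \[
    \big| X_u - X_{u'} - (t_u - t_{u'}) e^{i\theta_k} \big| \le 5 \beta 2^{-k}
    \qquad \text{and} \qquad
    |X_u - X_{u'}| \ge \tfrac 1{40} |t_u - t_{u'}| \,.
  \]
\end{lem}

\begin{proof}
  Let $u_k = 1$. For $1 \le j < n-k$ put
  $\eta_j = \frac 12 (u_{k+j} - u'_{k+j}) \in \{-1,0,1\}$ and
  $\phi_j = \theta_{k+j} - \theta_k \in [j\beta,2j\beta]$. Then
  \begin{equation}
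    \label{eq:secant}
    2^k e^{-i\theta_k} (X_u - X_{u'}) = d + \xi \,, \qquad
    \xi = \sum_j 2^{-j} \eta_j (e^{i\phi_j} - 1) + \zeta \,,
  \end{equation}
  where $\zeta$ collects the terms containing the variables $g$, so that
  $|\zeta| \le \beta/10$, and
  \[
    d = 2^k (t_u - t_{u'}) = 1 + \sum_j 2^{-j} \eta_j
      = 2^{k+1-n} + \sum_j 2^{-j} (1 + \eta_j) \,.
  \]
  Since $\sum_j j 2^{-j} \le 2$, we have $|\xi| \le 5\beta$. This is the first claim, and
  it implies the second one if $d \ge 10\beta$. If $d < 10\beta < 2^{-10}$, then the last
  formula for $d$ forces $n - k > 11$ and $\eta_1 = \cdots = \eta_{10} = -1$. Hence
  \[
    \Im \xi \le -\tfrac 12 \sin \beta + 2\beta \sum_{j > 10} j 2^{-j} + \frac{\beta}{10}
    \le -\frac{\beta}{4} \,,
  \]
  so $|d + \xi| \ge \beta/4 \ge d/40$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blind}]
  By Lemma~\ref{lem:secant} we have $|x - y| \ge c |t_u - t_{u'}|$ for $x \in B_u$ and
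  $y \in B_{u'}$. Therefore a disc of radius $r \ge 2^{-n}$ meets at most $C r 2^n$ of the
  discs $B_u$. Since the density of $\mu_\Gamma$ is at most $C2^n$, the growth estimate
  holds for all $r$.

  Triples with two points in the same disc $B_u$ contribute at most $C$ to
  $c^2(\mu_\Gamma)$. If the third point lies in another disc, this follows
  from~\eqref{eq:sine} and the bound
  $\int_{|x-z| \ge c2^{-n}} |x-z|^{-2} \, d\mu_\Gamma(z) \le C2^n$. Otherwise it follows
  from $c(x,y,z)^2 \le 4 |x-y|^{-1} |x-z|^{-1}$.

  Now let $u$ and $u'$ split at $k$, let $s = |t_u - t_{u'}|$, and choose $l \ge k$ with
  $2^{-l} \le s < 2^{1-l}$. We have $|\theta_l - \theta_k| \le 2\beta(l-k) \le 4\beta 2^{-k}/s$.
  Thus, by Lemma~\ref{lem:secant}, every line joining $B_u$ to $B_{u'}$ makes with the
  direction $e^{i\theta_l}$ an angle of at most $C\alpha(u,u')$, where
  \[
    \alpha(u,u') = \min \Big\{ 1, \frac{\beta 2^{-k} + 2^{-n}}{s} \Big\} \,.
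  \]
  Take points $x \in B_u$, $y \in B_{u'}$, $z \in B_{u''}$ with $s = t_{u'} - t_u > 0$ and
  $s' = t_{u''} - t_{u'} > 0$. Using~\eqref{eq:sine} we get
  \[
    c(x,y,z)^2 \le C \,
    \frac{\alpha(u,u')^2 + \alpha(u',u'')^2 + \beta^2 (1 + \log^2 (s/s'))}{(s+s')^2} \,.
  \]
  We sum this over all triples of words with the weight $2^{-3n}$. In the first term, the
  sum of $2^{-n} (s+s')^{-2}$ over $u''$ is at most $C/s$. There are at most $2^k j$ pairs
  $(u,u')$ which split at $k$ and have $s = 2^{1-n} j$. So the first term contributes at
  most
  \[
    C \sum_{k < n} 2^{k-n} \sum_{j \ge 1}
    \min \Big\{ 1, \frac{\beta 2^{n-k} + 1}{j} \Big\}^2
    \le C \sum_{k < n} (\beta + 2^{k-n}) \le C (n\beta + 1) \,.
  \]
  The second term is symmetric to the first. The third one contributes at most
  \[
    C \beta^2 \sum_{1 \le j,j' \le 2^n} \frac{1 + \log^2 (j/j')}{(j+j')^2} \le C \beta^2 n \,.
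  \]
  As $n\beta = 2\pi S$, we obtain $c^2(\mu_\Gamma) \le CS$, and Theorem~\ref{thm:mel} gives
  the bound for $\gamma(\Gamma)$.
\end{proof}

\section{A random blind rarely hits a thin set}
\label{sec:hit}

The goal of this section is the following estimate.

\begin{thm}
  \label{thm:hit}
  For every $\varepsilon \in (0,1]$ there is $m_\varepsilon$ such that the following holds
  for $m \ge m_\varepsilon$ and $S \ge 1$. Let $\cC$ be a finite collection of dyadic
  squares of levels $0,\ldots,n-1$, and let $K$ be the set of points which lie in at least
  $\varepsilon n$ squares of $\cC$. Then
  \[
    \EE |K - \Gamma| \le C_\varepsilon \Lambda(\cC)
    \Big( \frac 1{m^2} + \exp \Big( - \frac{c_\varepsilon S}{\log m} \Big) \Big) \,.
  \]
\end{thm}

We treat each turn separately. Consider the blind with one turn, so that $S = 1$ and
$n = m$. Let $w$ be a uniformly distributed word of length $m$, independent of the blind.
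For a Borel function $f \ge 0$ and $x \in \CC$ we define the random variable
\[
  Z_f(x) = \sum_{|u| = m} f(x + X_u - X_w) \,.
\]
It is the total weight collected by the blind when a random leaf is placed at $x$.

\begin{prop}
  \label{prop:turn}
  For every $\varepsilon \in (0,1]$ there is $p_\varepsilon > 0$ such that the following
  holds if $m$ is large in terms of $\varepsilon$. Let $\cC$ be a finite collection of
  dyadic squares of levels $0,\ldots,m-1$, and let $U$ be the set of points which lie in
  at least $\varepsilon m$ of them. Then there is a function $f \ge 0$, constant on squares
  of level $m$, such that
  \[
    2^m \int f \le \frac{4 \Lambda(\cC)}{\varepsilon m^2}
  \]
  and every square $R \subseteq U$ of level $m$ contains a point $x$ with
  $\EE e^{-Z_f(x)} \le 1 - p_\varepsilon / \log m$.
\end{prop}

Let us first see how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
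  For $0 \le j < S$ put $n_j = (j+1)m$. Let $\cC_j$ consist of the squares of $\cC$ with
  level in $[jm,n_j)$, and let $U_j$ be the set of points lying in at least
  $\varepsilon m/2$ of them. We apply Proposition~\ref{prop:turn}, with $\varepsilon/2$, to
  $\cC_j$ dilated by $2^{jm}$. Undoing the dilation we get a function $f_j$, constant on
  squares of level $n_j$, with $2^{n_j} \int f_j \le C_\varepsilon \Lambda(\cC_j)/m^2$. Set
  \[
    \tilde f_j(y) = \sup_{|y' - y| \le 5 \cdot 2^{-n_j}} f_j(y')
    \qquad \text{and} \qquad
    W(z) = \sum_{j < S} \sum_{|u| = n_j} \tilde f_j(z + X_u) \,.
  \]
  Then $\int \tilde f_j \le C \int f_j$, hence
  \begin{equation}
    \label{eq:W}
    \int W(z) \, dz \le C_\varepsilon \Lambda(\cC) / m^2 \,.
  \end{equation}

  For $Q \in \cC$ of level $k$ let $\mathcal J(Q) = \{ j : n_j \le k, \ Q \subseteq U_j \}$.
  Call $Q$ \emph{deep} if $\# \mathcal J(Q) \ge \varepsilon S/2 - 1$. A point $x \in K$
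  belongs to $U_j$ for at least $\varepsilon S/2$ values of $j$. If $j$ is the largest of
  them, then any square of $\cC_j$ containing $x$ is deep. So the deep squares cover $K$.
  By~\eqref{eq:tail}, if $z + \Gamma$ meets a square $Q$ of level $k < n$, then for some word
  $w$ of length $k$ the point $z + X_w$ lies in $Q^* = \{ y : \dist(y,Q) \le 2\ell(Q) \}$.
  Since $1 \le W + e^{-W}$, we obtain
  \begin{equation}
    \label{eq:split}
    |K - \Gamma| \le \int W(z) \, dz
    + \sum_{Q \text{ deep}} \ \sum_{2^{-|w|} = \ell(Q)} \int_{Q^*} e^{-W(y - X_w)} \, dy \,.
  \end{equation}

  Fix a deep square $Q$ of level $k$ and $y \in Q^*$, and let $w$ be a uniformly distributed
  word of length $k$, independent of the blind. For $j \in \mathcal J(Q)$ let $x_j$ be the
  point supplied by Proposition~\ref{prop:turn} in the square of level $n_j$ containing $Q$.
  By~\eqref{eq:tail} we have $|y - x_j| + |X_w - X_{w|n_j}| \le 5 \cdot 2^{-n_j}$, so
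  \[
    W(y - X_w) \ge \sum_{j \in \mathcal J(Q)} Z^{(j)} \,,
    \qquad
    Z^{(j)} = \sum_{|u| = n_j, \ u|jm = w|jm} f_j(x_j + X_u - X_{w|n_j}) \,.
  \]
  The variable $Z^{(j)}$ is determined by $\theta_{jm}$ modulo $2\pi$, by $v_j$, by the letters
  of $w$ with indices in $[jm,n_j)$, and by the variables $g_u$ in the $m$ generations which
  follow the word $w|jm$. The angle $\theta_{jm}$ is uniform modulo $2\pi$, so $Z^{(j)}$ has the
  law of the variable from Proposition~\ref{prop:turn}, and
  $\EE e^{-Z^{(j)}} \le 1 - p_{\varepsilon/2}/\log m$. Moreover
  \[
    \theta_{(j+2)m} = \theta_{jm} + m v_j + m v_{j+1} \,,
  \]
  where $m v_{j+1}$ is uniform on $[2\pi,4\pi]$. It follows that the variables $Z^{(j)}$ with $j$
  of a fixed parity are independent. Using the more frequent parity in $\mathcal J(Q)$ we get
  \[
    \EE e^{-W(y - X_w)} \le C_\varepsilon \exp(-c_\varepsilon S / \log m) \,.
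  \]
  As $2^k |Q^*| \le C \ell(Q)$, the theorem follows from~\eqref{eq:W} and~\eqref{eq:split}.
\end{proof}

It remains to prove Proposition~\ref{prop:turn}, and from now on $S = 1$ in this section. Let
$L_k$ be the set of the $2^{m-k-1}$ words of length $m$ which split from $w$ at $k$. Let $\cG$ be
the $\sigma$-algebra generated by $\theta_0$, $v_0$, $w$ and $g_{w|1},\ldots,g_{w|m}$. Given
$\cG$, the collections $(X_u)_{u \in L_k}$ for $0 \le k < m$ are independent. We put
$m' = m - 2\log_2 m$.

\begin{lem}
  \label{lem:density}
  Let $m$ be large and $0 \le k \le m'$. There is a $\cG$-measurable random function $\psi_k$
  such that
  \[
    \EE \Big[ \sum_{u \in L_k} \varphi(X_u - X_w) \,\Big|\, \cG \Big] = 2^m \int \varphi \psi_k
  \]
  for all Borel $\varphi \ge 0$, and for almost every $y$
  \begin{align}
    \label{eq:upper}
    \psi_k(y) &\le C \beta^{-1} 2^k \, \one \{ |\Im (y e^{-i\theta_k})| \le 5\beta 2^{-k} \} \,, \\
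    \label{eq:lower}
    \EE \psi_k(y) &\ge c 2^k \qquad \text{if } \ 2^{-k-1} < |y| \le 2^{-k} \,.
  \end{align}
\end{lem}

\begin{proof}
  All words $u \in L_k$ have the same prefix of length $k+1$. Hence $X_u - X_w = V_u + G$, where
  $G = 2^{-k-1} g_{u|(k+1)}$ is uniform in $B(0,r)$, $r = 2^{-k}\beta/40$, and is independent of
  $\cG$ and of all the $V_u$. So we may take
  \[
    \psi_k(y) = \frac{2^{-m}}{\pi r^2} \,
    \EE \big[ \# \{ u \in L_k : |V_u - y| \le r \} \,\big|\, \cG \big] \,.
  \]
  By Lemma~\ref{lem:secant}, the numbers $t_u$ of the words counted here differ by at most $80r$.
  Since $r \ge 2^{-m}$, there are at most $C r 2^m$ such words. The same lemma shows that
  $\psi_k$ vanishes almost everywhere outside the strip in~\eqref{eq:upper}. This
  proves~\eqref{eq:upper}.

  Let $u$ be uniform in $L_k$ and $V = V_u$. For~\eqref{eq:lower} it suffices to show that
  $\PP(|V - y| \le r) \ge c\beta^2$. The law of $V$ is invariant under rotations, so
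  \[
    \PP(|V - y| \le r) \ge c \beta \, \PP \big( \big| |V| - |y| \big| \le r/2 \big) \,.
  \]
  Up to sign, $2^k e^{-i\theta_k} V$ has the form $d + \xi$ from~\eqref{eq:secant}, with the
  contribution of $G$ removed from $\zeta$. The conditional law of $\zeta$ given $u$ and $w$ does
  not depend on these words, so $\zeta$ is independent of $d$. We have
  $\Re \xi = \Re \zeta + O(\beta^2)$ and $|\Im \xi| \le 5\beta$, hence
  \[
    2^k |V| = d + \Re \zeta + O(\beta^2) \qquad \text{if } d \ge \tfrac 14 \,.
  \]
  The variable $d = 2^k |t_u - t_w|$ takes each multiple of $2^{k+1-m}$ in $[\frac 14, \frac 54]$
  with probability at least $c 2^{k-m}$, and $2^{k-m} \le m^{-2}$. Therefore the event
  $\big| d + \Re \zeta - 2^k |y| \big| \le \beta/100$ has probability at least $c\beta$. For large
  $m$ it implies $\big| |V| - |y| \big| \le r/2$.
\end{proof}

The next lemma says that a measure with density at least $1/m$ at many scales is noticed during
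one turn, whatever its geometry.

\begin{lem}
  \label{lem:notice}
  Let $\varepsilon \in (0,1]$ and let $m$ be large in terms of $\varepsilon$. Let $0 \le f \le 1$ be
  a Borel function with bounded support and let $\nu = 2^m f \, dx$ be nonzero. Let $x$ be a
  random point with law $\nu/\|\nu\|$, independent of the blind and of $w$, and put
  \[
    H(x) = \{ 0 \le k < m : \nu(B(x,2^{-k})) \ge 2^{-k}/m \} \,.
  \]
  If $\EE \# H(x) \ge \varepsilon m/3$, then
  $\EE \big[ 1 - e^{-Z_f(x)} \big] \ge c_\varepsilon / \log m$.
\end{lem}

\begin{proof}
  Write $Z = Z_f(x)$, $M_k(y) = \nu(B(y,2^{-k}))$ and $a_k = m 2^k M_k$. For $0 \le k \le m'$ we
  define the symmetric kernel
  \[
    \kappa_k(y,y') = \frac{\one \{ 2^{-k-1} < |y - y'| \le 2^{-k} \}}{1 + a_k(y) + a_k(y')} \le 1 \,.
  \]
  It satisfies
  \begin{equation}
    \label{eq:row}
    \int \kappa_k(y,y') \, d\nu(y') \le 2^{-k}/m \,.
  \end{equation}
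  Set
  \begin{gather*}
    Y_k = \sum_{u \in L_k} \kappa_k(x, x + X_u - X_w) f(x + X_u - X_w) \,, \\
    J_k = \EE[Y_k \,|\, x,\cG] = \int \kappa_k(x,y) \psi_k(y - x) \, d\nu(y) \,,
    \qquad J = \sum_{0 \le k \le m'} J_k \,.
  \end{gather*}

  \emph{Step 1: $\EE J \ge c_\varepsilon$.} In this step $M_k$, $a_k$ and $H$ are evaluated at $x$.
  Let $d_k = \log_2 (M_k/M_{k+1}) \ge 0$. The difference $\log_2^+ a_{k+1} - \log_2^+ a_k$ is at
  least $1 - d_k$ for $k \in H$, and it is nonnegative for the other $0 \le k < m$. Since $f \le 1$
  gives $a_m \le \pi m$, we obtain
  \begin{equation}
    \label{eq:tele}
    \sum_{k \in H} d_k \ge \# H - \log_2 (\pi m) \,.
  \end{equation}
  Let $b \ge 2$ and $D = \sum_{k=-1}^{m-1} d_k \one \{ d_k > b \}$. Call $k \in H$ \emph{good} if
  $d_k \ge \frac 12$ and $d_{k-1} \le b$. The left-hand side of~\eqref{eq:tele} is at most
  $\frac 12 \# H + b \, \# \{ k \in H : d_k \ge \frac 12 \} + D$, and at most $D/b$ indices
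  $k \in H$ satisfy $d_{k-1} > b$. Hence
  \[
    b \cdot \# \{ \text{good } k \} \ge \tfrac 12 \# H - \log_2 (\pi m) - 2D \,.
  \]
  If $x$ lies in a square $R$ of level $k+2$, then $M_{k+1} \ge \nu(R)$ and $M_k \le \nu(10R)$.
  Summing over $R$ we get $\EE 2^{d_k} \le C$, and therefore $\EE D \le C m b 2^{-b}$. We fix
  $b = b(\varepsilon)$ so that $2 \EE D \le \varepsilon m/24$. For large $m$ the expected number of
  good indices $k \le m'$ is then at least $c_\varepsilon m$.

  If $k$ is good and $|x - y| \le 2^{-k}$, then $a_k(y) \le m 2^k M_{k-1} \le 2^b a_k$. Thus
  \[
    2^k \int \kappa_k(x,y) \, d\nu(y) \ge \frac{2^k (M_k - M_{k+1})}{(2 + 2^b) a_k}
    \ge \frac{c_\varepsilon}{m} \,.
  \]
  Together with~\eqref{eq:lower} this gives $\EE J \ge c_\varepsilon$.

  \emph{Step 2: $\EE J^2 \le C \log m$.} Fix $x$. By~\eqref{eq:upper} we have
  $J_k \le C \tau_k(\theta_k)$, where
  \[
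    \tau_k(\theta) = \frac{2^k}{\beta} \int \kappa_k(x,y) \,
    \one \{ |\Im ((y-x) e^{-i\theta})| \le 5\beta 2^{-k} \} \, d\nu(y) \,.
  \]
  If $|y - x| > 2^{-k-1}$, the indicator is nonzero on a set of $\theta \in [0,2\pi]$ of measure at
  most $C\beta$. So~\eqref{eq:row} yields $\tau_k \le 1$ and $\int_0^{2\pi} \tau_k \le C/m$. For
  $k < l$ the angle $\theta_k$ is uniform modulo $2\pi$ and independent of
  $\theta_l - \theta_k = (l-k) v_0$, which is uniform on an interval of length
  $(l-k)\beta \le 2\pi$. Hence the pair $(\theta_k,\theta_l)$ has density at most $Cm/(l-k)$ on the
  torus, and
  \[
    \EE J^2 \le C \sum_k \frac 1m + C \sum_{k < l} \frac 1{m(l-k)} \le C \log m \,.
  \]

  \emph{Step 3: truncation.} For a word $u$ of length $m$ let $\sigma_{k,u}(z)$ be the sum of
  $f(z + X_{u'})$ over the words $u'$ of length $m$ with $u'|(k+1) = u|(k+1)$. Put
  \[
    Z_k^{\mathrm{in}} = \sigma_{k,w}(x - X_w) \qquad \text{and} \qquad
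    Z_k^{\mathrm{out}} = \sigma_{k,u}(x - X_w) \quad (u \in L_k) \,.
  \]
  The substitution $z = x - X_w$ shows that $\|\nu\| \, \EE [ Y_k \one \{ Z_k^{\mathrm{out}} > 1 \} ]$
  equals
  \[
    \int \EE \sum_{(u,u')} \kappa_k(z + X_u, z + X_{u'}) f(z + X_u) f(z + X_{u'})
    \, \one \{ \sigma_{k,u}(z) > 1 \} \, dz \,,
  \]
  where we sum over ordered pairs of words of length $m$ which split at $k$. Exchanging $u$ and
  $u'$ we see that $Z_k^{\mathrm{out}}$ may be replaced by $Z_k^{\mathrm{in}}$. Given $x$ and $\cG$,
  the variables $Y_k$ and $Z_k^{\mathrm{in}}$ are independent, and $Z_k^{\mathrm{in}} \le Z$.
  Therefore
  \begin{equation}
    \label{eq:swap}
    \EE [ Y_k \one \{ Z_k^{\mathrm{out}} > 1 \} ]
    = \EE [ J_k \one \{ Z_k^{\mathrm{in}} > 1 \} ] \le \EE [ J_k \one \{ Z > 1 \} ] \,.
  \end{equation}

  Let $q = \EE[1 - e^{-Z}]$, so that $\PP(Z > 1) \le 2q$. The variables
  $Y_k' = Y_k \one \{ Z_k^{\mathrm{out}} \le 1 \}$ take values in $[0,1]$, they are independent given
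  $x$ and $\cG$, and their sum is at most $Z$. Let $J' = \sum_k \EE[Y_k' \,|\, x,\cG] \le J$. Since
  $e^{-t} \le 1 - t/2$ on $[0,1]$, we have
  \[
    q \ge \EE \big[ 1 - e^{-J'/2} \big] \ge \tfrac 14 \EE \min \{ J', 1 \} \,.
  \]
  Note that $(J')^2 \le \min \{ J', 1 \} (1 + J^2)$. Now~\eqref{eq:swap} and the Cauchy--Schwarz
  inequality give
  \[
    \EE J \le \EE J' + \EE [ J \one \{ Z > 1 \} ] \le 4 \sqrt{q (1 + \EE J^2)} \,,
  \]
  and the lemma follows from Steps 1 and 2.
\end{proof}

The lemma concerns only a typical point of $\nu$. To reach every square of $U$ we choose $f$ by a
variational argument.

\begin{proof}[Proof of Proposition~\ref{prop:turn}]
  Let $c_\varepsilon \le 1$ be the constant from Lemma~\ref{lem:notice}. Put
  $p_\varepsilon = c_\varepsilon/2$ and $p = p_\varepsilon/\log m$. On the finite dimensional cone of
  functions $f = \sum_R f_R \one_R$, where $f_R \ge 0$ and $R$ runs over the squares of level $m$ in
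  $U$, consider
  \[
    \Psi(f) = \int \EE \Big[ 1 - \exp \Big( - \sum_{|u| = m} f(z + X_u) \Big) \Big] dz
    - (1-p) 2^m \int f \,.
  \]
  The first term is at most $|U - B(0,2)|$, so $\Psi$ attains its maximum at some $f$. We have
  \[
    \frac{\partial \Psi}{\partial f_R} = 2^m \int_R \big( \EE e^{-Z_f(x)} - (1-p) \big) \, dx \,.
  \]
  At the maximum this derivative is nonpositive, which provides the required point in every $R$.
  If $f_R > 0$ it vanishes, and since $Z_f(x) \ge f(x)$, we get $f \le -\log(1-p) \le 1$. Let
  $\nu = 2^m f \, dx$. Multiplying the derivatives by $f_R$ and summing we obtain
  \begin{equation}
    \label{eq:EL}
    \int \EE \big[ 1 - e^{-Z_f(x)} \big] \, d\nu(x) = p \|\nu\| \,.
  \end{equation}

  Suppose that $\|\nu\| > 4\Lambda(\cC)/(\varepsilon m^2)$. Call $Q \in \cC$ \emph{light} if
  $\nu(Q) < 2\ell(Q)/m$. The masses of the light squares add up to at most
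  $2\Lambda(\cC)/m \le \frac 12 \varepsilon m \|\nu\|$. Hence a point $x$ with law $\nu/\|\nu\|$ lies on
  average in at least $\varepsilon m/2$ squares of $\cC$ which are not light. If such a square has
  level $k \ge 1$, then $k - 1 \in H(x)$. So $\EE \# H(x) \ge \varepsilon m/2 - 1 \ge \varepsilon m/3$,
  and Lemma~\ref{lem:notice} contradicts~\eqref{eq:EL}.
\end{proof}

\section{Every family has almost linear distortion}
\label{sec:dist}

We can now prove the quantitative part of the main theorem.

\begin{thm}
  \label{thm:dist}
  Let $N \ge 2$. Every family satisfies $D_N \ge cN/\log^5 N$. The intersections of the plane
  $\CC = \R^2 \times \{0\}$ with the paths of Brownian motion in $\R^3$ started at $(0,0,1)$ form a
  family with $D_N \le CN$.
\end{thm}

\begin{proof}
  Since $D_N \ge 1$, in the lower bound we may assume that $N$ is large. Suppose
  that~\eqref{eq:ab} holds. Analytic capacity is homogeneous, so after a similarity, which does not
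  change $b/a$, we may assume that~\eqref{eq:ab} holds for unions of closed squares of level $N-3$ in
  $Q_0 = [-4,4]^2$. Take
  \[
    S = \lceil C_1 \log^2 N \rceil \,, \qquad m = \lfloor (N-3)/S \rfloor \,, \qquad n = Sm \,,
  \]
  with an absolute constant $C_1$ so large that, for $\varepsilon = 1$, the exponential term in
  Theorem~\ref{thm:hit} is at most $m^{-2}$. Let $z$ be uniform in $[0,1]^2$ and independent of
  $\Gamma$, and let $E \subseteq Q_0$ be the union of the closed squares of level $n$ which meet
  $z + \Gamma$. By Theorem~\ref{thm:blind} we always have
  \begin{equation}
    \label{eq:Tlow}
    T(E) \ge a \gamma(E) \ge c a S^{-1/2} \,.
  \end{equation}

  For a dyadic square $Q \subseteq Q_0$ let $\hat Q$ be the closure of $3Q \cap Q_0$. Let $\cC_\omega$
  consist of those $Q \subseteq Q_0$ of levels $0,\ldots,n-1$ for which $F_\omega$ meets $\hat Q$. Since
  $T(\hat Q) \le b \gamma(\hat Q) \le C b \ell(Q)$, we have
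  \[
    \int \Lambda(\cC_\omega) \, d\lambda(\omega) = \sum_Q \ell(Q) T(\hat Q) \le C b n \,.
  \]
  If $F_\omega$ meets $E$, then some point of $z + \Gamma$ lies in $n$ squares of $\cC_\omega$. By
  Theorem~\ref{thm:hit}, for fixed $\omega$ this has probability at most $C \Lambda(\cC_\omega)/m^2$.
  Integrating in $\omega$ we get
  \[
    \EE \, T(E) \le C b n/m^2 \le C b S^2/N \,.
  \]
  Comparison with~\eqref{eq:Tlow} gives $b/a \ge c N S^{-5/2} \ge cN/\log^5 N$.

  For Brownian motion and compact $E \subseteq [0,1]^2$, the probability $T(E)$ is comparable to the
  Newtonian capacity $\capa(E)$ (see~\cite[Chapter 8]{MP}). This is the largest mass of a measure
  $\nu$ on $E$ with $\int |x-y|^{-1} \, d\nu(y) \le 1$ for all $x$. The Cauchy transform of such a
  measure is bounded by $1$, so $\capa(E) \le \gamma(E)$. Let $E$ be a union of closed squares of
  level $N$. Frostman's construction gives a measure $\nu$ on $E$, uniform on each of these squares,
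  with $\|\nu\| \ge c \HM^1_\infty(E)$ and $\nu(Q) \le \ell(Q)$ for all dyadic $Q$. Its potential is at
  most $CN$. Hence $\gamma(E) \le C \HM^1_\infty(E) \le C N \capa(E)$.
\end{proof}

\section{Construction of a non-removable set with zero hitting measure}
\label{sec:constr}

The first statement of the main theorem is a consequence of the following result. Note that the
random set in it does not depend on the family.

\begin{thm}
  \label{thm:constr}
  Let $h$ be a gauge with $\liminf_{r \to 0} h(r)/r = 0$. There is a random compact set $E$ such that
  \begin{itemize}
  \item every realization satisfies $\gamma(E) \ge c$ and $\HM^h(E) = 0$;
  \item if a family has $T(G) = 0$ for all compact sets $G$ with $\HM^1(G) = \HM^h(G) = 0$, then
    $T(E) = 0$ almost surely.
  \end{itemize}
\end{thm}

Indeed, a family which detects removability among sets of $\sigma$-finite $\HM^h$ measure satisfies
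the assumption of the second item by Painlev\'e's estimate, and then it fails on $E$. On the other
hand, if $\liminf_{r \to 0} h(r)/r > 0$, then sets of $\sigma$-finite $\HM^h$ measure have
$\sigma$-finite length, and lines detect their removability by Theorem~\ref{thm:dt}.

We obtain $E$ by repeatedly replacing a measure with a sparse array of small blinds. Put
$\varepsilon_i = 4^{-i}$ for $i \ge 0$.

\begin{lem}
  \label{lem:set}
  Let $h$ be as in Theorem~\ref{thm:constr}. There are a random compact set $E \subseteq [-3,3]^2$,
  integers $n_i \ge 1$ and negative powers $\varrho_i$ of $2$, with $n_i$ and $\varrho_i$ not random,
  such that
  \begin{enumerate}
  \item[(a)] every realization satisfies $\gamma(E) \ge c$ and $\HM^h(E) = 0$;
  \item[(b)] $\varrho_{i+1} < 2^{-n_i} \varrho_i$ and $h(4\varrho_i) \le 2^{-n_i} \varrho_i$;
  \item[(c)] if $\cC$ is a finite collection of dyadic squares with sides $2^{-k} \varrho_i$,
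    $0 \le k < n_i$, and $\Lambda(\cC) \le n_i/\varepsilon_i$, then the probability that some point of
    $E$ lies in at least $\varepsilon_i n_i$ squares of $\cC$ is at most $\varepsilon_i$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We construct decreasing random compact sets $E_i$ and random probability measures $\mu_i$ with
  \begin{equation}
    \label{eq:ind}
    \mu_i(B(x,r)) \le (3 - 2^{1-i}) r
    \qquad \text{and} \qquad
    c^2(\mu_{i+1}) \le c^2(\mu_i) + 2^{-i} \,.
  \end{equation}
  The density of $\mu_i$ will be at most $A_i$, and the $\delta_i$-neighbourhood of $\supp \mu_i$ will
  lie in $E_i$, where $A_i$ and $\delta_i > 0$ are not random. Let $\mu_0$ be the normalized area on
  $B(0,1)$, let $E_0 = B(0,2)$ and $A_0 = \delta_0 = 1$.

  Suppose that $E_i$ and $\mu_i$ are given. For an integer $m$ put $S = \lceil \log^3 m \rceil$ and
  $n_i = Sm$, and let $L$ be the least power of $2$ with $L \ge C_0 2^i A_i S^{1/2}$, where $C_0$ is a
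  large absolute constant. Then $L n_i/m^2 \to 0$ as $m \to \infty$. We first choose $m$ large. Next we
  choose a small negative power $s$ of $2$ and set $\varrho_i = L s^2$. Since $h$ is nondecreasing and
  $\liminf_{r \to 0} h(r)/r = 0$, there are arbitrarily small $s$ for which
  \begin{equation}
    \label{eq:s}
    2s < \delta_i \,, \qquad 16 \varrho_i \le s \,, \qquad
    h(4\varrho_i) \le 2^{-i-n_i} \varrho_i / L \,.
  \end{equation}
  Let $\Gamma_i$ be a new, independent blind with parameters $m$ and $S$. For each dyadic square $R$ of
  side $s$ with $\mu_i(R) > 0$ take the copy $z_R + \varrho_i \Gamma_i$, where $z_R$ is the centre of
  $R$. There are at most $C s^{-2}$ copies. Let $E_{i+1}$ be their union, and let $\mu_{i+1}$ be the sum
  of the corresponding copies of $\mu_{\Gamma_i}$ with the weights $\mu_i(R)$. By~\eqref{eq:s} the
  copies lie in $E_i$ and are at least $3s/4$ apart. We may take
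  $\delta_{i+1} = 2^{-n_i-1} \varrho_i$ and $A_{i+1} = C 2^{n_i} \varrho_i^{-2}$, and then~(b) follows
  from~\eqref{eq:s}.

  We check the growth condition in~\eqref{eq:ind}. A disc of radius $r \le s/4$ meets at most one copy,
  so by Theorem~\ref{thm:blind} its measure is at most $C A_i s^2 r/\varrho_i = C A_i r/L \le r$. For
  $r > s/4$ we have
  \begin{equation}
    \label{eq:big}
    \mu_{i+1}(B(x,r)) \le \mu_i(B(x,r+2s))
    \le \min \{ C A_i r^2, (3 - 2^{1-i})(r + 2s) \} \,.
  \end{equation}
  If $s$ is small, the first bound suffices for $r \le \sqrt s$ and the second one for $r > \sqrt s$.

  To estimate $c^2(\mu_{i+1})$ we fix a small $\eta > 0$, require $s \le \eta/8$, and divide the triples
  into three groups.
  \begin{itemize}
  \item By Theorem~\ref{thm:blind} and scaling, the triples lying in a single copy contribute at most
    $\sum_R C S \mu_i(R)^3 \varrho_i^{-2} \le C S A_i^2/L^2 \le 2^{-i}/3$.
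  \item Consider the other triples which have a side shorter than $\eta$. Their diameter is at least
    $3s/4$. By~\eqref{eq:sine} and~\eqref{eq:big}, those with diameter in $[r,2r)$ contribute at most
    $C A_i^2 \min\{\eta,r\}^2$. The sum over dyadic $r \le 4$ is at most $2^{-i}/3$ if $\eta$ is small in
    terms of $A_i$ and $i$.
  \item The measure $\mu_{i+1}$ is transported to $\mu_i$ by moving points at most $2s$, and
    $c(x,y,z)^2$ is uniformly continuous on the triples in $B(0,2)$ with all sides at least $\eta/2$. So
    the remaining triples contribute at most $c^2(\mu_i) + 2^{-i}/3$ if $s$ is small in terms of $\eta$
    and $i$.
  \end{itemize}
  This proves~\eqref{eq:ind}, and none of our choices depends on the realization.

  Let $E = z + \bigcap_i E_i$, where $z$ is uniform in $[0,1]^2$ and independent of all the blinds. A weak
  limit point $\mu$ of $(\mu_i)$ is a probability measure on $\bigcap_i E_i$. By~\eqref{eq:ind} and lower
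  semicontinuity, $\mu(B(x,r)) \le 3r$ and $c^2(\mu) \le C$. Hence $\gamma(E) \ge c$ by
  Theorem~\ref{thm:mel}. The copies which form $E_{i+1}$ have diameter at most $4\varrho_i$, and
  $s^{-2} h(4\varrho_i) \le 2^{-i}$ by~\eqref{eq:s}. This proves~(a).

  Let $\cC$ be as in~(c) and let $K$ be the set of points lying in at least $\varepsilon_i n_i$ of its
  squares. For large $m$ the exponential term in Theorem~\ref{thm:hit}, with
  $\varepsilon = \varepsilon_i$, is at most $m^{-2}$. After scaling, that theorem gives
  \[
    \PP(E \cap K \ne \emptyset) \le C s^{-2} \, \EE |K - \varrho_i \Gamma_i|
    \le C_{\varepsilon_i} \frac{\varrho_i \Lambda(\cC)}{s^2 m^2}
    \le C_{\varepsilon_i} \frac{L n_i}{\varepsilon_i m^2} \,.
  \]
  The right-hand side does not depend on $s$, and it is at most $\varepsilon_i$ if $m$ was chosen large
  enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
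  Take $E$ from Lemma~\ref{lem:set} and suppose that $T(E) > 0$ with positive probability. We shall find
  a compact set $G$ with $\HM^1(G) = \HM^h(G) = 0$ and $T(G) > 0$. Passing to an equivalent measure, we
  may assume that $\lambda$ is a probability.

  The event $\{ F_\omega \cap E \ne \emptyset \}$ has positive $\lambda \otimes \PP$ measure. On this event
  we select a point of $F_\omega \cap E$ by the Jankov--von Neumann theorem. After discarding a null set,
  the selection is Borel. For fixed $\omega$, let $\nu_\omega$ be the image of $\PP$, restricted to the
  event, under the selection. Then $\nu_\omega$ is carried by $F_\omega \cap [-3,3]^2$, we have
  $\int \|\nu_\omega\| \, d\lambda > 0$, and
  \begin{equation}
    \label{eq:dom}
    \nu_\omega(K) \le \PP(E \cap K \ne \emptyset) \qquad \text{for all Borel sets } K \,.
  \end{equation}

  Let $\cC_{i,\omega}$ consist of the dyadic squares $Q$ with sides $2^{-k} \varrho_i$, $0 \le k < n_i$, such
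  that $\nu_\omega(Q) \ge \varepsilon_i \ell(Q)$. Since $\|\nu_\omega\| \le 1$, we have
  $\Lambda(\cC_{i,\omega}) \le n_i/\varepsilon_i$. By~\eqref{eq:dom} and Lemma~\ref{lem:set}(c), the points
  lying in at least $\varepsilon_i n_i$ of these squares have $\nu_\omega$ measure at most $\varepsilon_i$.
  No point lies in more than $n_i$ of them, so
  \[
    \sum_{Q \in \cC_{i,\omega}} \nu_\omega(Q) \le 2 \varepsilon_i n_i \,.
  \]
  We integrate in $\omega$ and choose the best of the $n_i$ side lengths. This gives a number
  $r_i = 2^{-k_i} \varrho_i$, independent of $\omega$, such that the union $K_{i,\omega}$ of the squares of
  $\cC_{i,\omega}$ with side $r_i$ satisfies $\int \nu_\omega(K_{i,\omega}) \, d\lambda \le 2\varepsilon_i$. Fix
  $i_0$ with $\sum_{i \ge i_0} 2\varepsilon_i < \int \|\nu_\omega\| \, d\lambda$. For all $\omega$ in a set
  $\Omega'$ of positive measure, $F_\omega \setminus \bigcup_{i \ge i_0} K_{i,\omega}$ contains a compact set
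  $F'_\omega$ with $\nu_\omega(F'_\omega) > 0$. The restriction $\nu'_\omega$ of $\nu_\omega$ to $F'_\omega$
  satisfies
  \begin{equation}
    \label{eq:thin}
    \nu'_\omega(Q) \le \varepsilon_i r_i
    \qquad \text{for all dyadic $Q$ of side $r_i$, } i \ge i_0 \,.
  \end{equation}

  By Lemma~\ref{lem:set}(b), the numbers $P_i = 2^{-i} r_i$ for $i \ge i_0$ decrease, and
  $h(2r_i) \le r_i$. Put $P_{i_0-1} = 1$. For each $i \ge i_0$ retain every dyadic square of side $r_i$ in
  $[-4,4]^2$ with probability $P_i/P_{i-1}$, all choices being independent. A square \emph{survives} if it
  is retained together with all its ancestors of sides $r_j$, $j \ge i_0$. Let $G_i$ be the union of the
  surviving squares of side $r_i$, and let $G = \bigcap_i \overline{G_i}$. The expected number of squares
  in $G_i$ is $64 \cdot 2^{-i}/r_i$, so almost surely $\HM^1(G) = \HM^h(G) = 0$.

  Fix $\omega \in \Omega'$ and let $W_i = \nu'_\omega(G_i)/P_i$, so that $\EE W_i = \|\nu'_\omega\|$. Two points
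  belong to $G_i$ simultaneously with probability $P_i^2/P_j$, where $j \le i$ is the last index for which
  they share a square of side $r_j$, and $j = i_0 - 1$ if there is no such index $j \ge i_0$.
  Using~\eqref{eq:thin} we get
  \[
    \EE W_i^2 \le 1 + \sum_{j \ge i_0} \frac 1{P_j} \sum_{\ell(Q) = r_j} \nu'_\omega(Q)^2
    \le 1 + \sum_{j \ge i_0} 2^j \varepsilon_j \le 3 \,.
  \]
  Hence $\PP(G_i \cap F'_\omega \ne \emptyset) \ge \|\nu'_\omega\|^2/3$ for every $i$. The sets $G_i$ decrease
  and $F'_\omega$ is compact, so $G$ meets $F_\omega$ with positive probability. This holds for every
  $\omega \in \Omega'$. By Fubini's theorem $T(G) > 0$ with positive probability, so some realization of $G$
  has all the required properties.
\end{proof}

\end{document}
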